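\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
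\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Exponential equidistribution on K3 surfaces]{Exponential equidistribution for large automorphism groups of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random walks on a K3 surface driven by a non-elementary group of automorphisms that contains a parabolic element and preserves no proper algebraic subset. In any effective family of such actions, outside a set of parameters of Hausdorff dimension zero, the walk equidistributes exponentially fast from every starting point, towards the canonical volume or towards the area of an invariant totally real surface. In particular, on almost every Wehler surface the convergence to the volume is exponential and uniform in the starting point. On every surface of the above type, the convergence is exponential outside a zero-dimensional set of starting points. We use no arithmetic assumption: its role is played by expansion in the directions in which the surface deforms.
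\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Invariant measures and random walks}
Let $X$ be a K3 surface, $\Omega$ a nowhere vanishing holomorphic $2$-form, and $\vol_X$ the probability measure proportional to $\Omega\wedge\overline\Omega$. A group $\Gamma$ of automorphisms of $X$ is \textbf{non-elementary} when its image in $\mathsf{GL}(H^2(X;\Z))$ contains a non-abelian free group. An automorphism is \textbf{parabolic} when its action on $H^2(X;\Z)$ is virtually unipotent and of infinite order. We call the pair $(X,\Gamma)$ \textbf{admissible} if $\Gamma$ is non-elementary, contains a parabolic element, and preserves no non-empty proper algebraic subset.

Cantat and Dujardin \cite{CD1} determined the orbit closures and the invariant measures of admissible pairs. The points with a non-dense orbit form a compact, smooth, totally real surface $\Sigma$, which may be empty. On each connected component $\Sigma_j$, the form $\Omega$ induces a probability measure $\vol_{\Sigma_j}$. Every invariant probability measure is a combination of $\vol_X$ and of the $\vol_{\Sigma_j}$.

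Let $\nu$ be a finitely supported probability measure whose support generates $\Gamma$. We write $\gamma_n=f_n\circ\cdots\circ f_1$, where the $f_i$ are independent with law $\nu$. By \cite{CD3} and a theorem of Roda \cite{R}, all $\nu$-stationary measures are invariant, and one deduces that the law of $\gamma_nx$ equidistributes in Ces\`aro average. This argument gives no speed. Our purpose is to prove an exponential rate, as Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} did for linear walks on tori.

\subsection{Exponential equidistribution in families}
By an \textbf{effective family} we mean a proper holomorphic submersion $p\colon\cX\to T$ onto a connected complex manifold, whose fibers $X_t$ are K3 surfaces, and whose Kodaira--Spencer map is injective at every point. We set $d_\Sigma(x)=\min(1,\dist(x,\Sigma))$, with $d_\Sigma=1$ if $\Sigma$ is empty. The norm $\norm{\psi}_{\Lip}$ is the sum of the uniform norm and of the Lipschitz constant of $\psi$.

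\begin{mthm}\label{thm:A}
Let $p\colon\cX\to T$ be an effective family. Let $\Gamma$ be a finitely generated group acting holomorphically on $\cX$ and preserving each fiber. There is a subset $\cE\subset T$ of Hausdorff dimension $0$ with the following property.

Let $t\in T\setminus\cE$, put $X=X_t$, and assume that $(X,\Gamma)$ is admissible. Let $\nu$ be any finitely supported probability measure whose support generates $\Gamma$. There are $C,c>0$ such that, for every $n\geq0$ and every Lipschitz function $\psi$ on $X$:
\begin{enumerate}[\em (a)]
\item for every $x\in X\setminus\Sigma$,
\[
\Big|\E\,\psi(\gamma_nx)-\int\psi\,d\vol_X\Big|\leq \frac{Ce^{-cn}}{d_\Sigma(x)}\,\norm{\psi}_{\Lip};
\]
\item for every $x\in\Sigma$,
\[
\Big|\E\,\psi(\gamma_nx)-\sum_j\Prob(\gamma_nx\in\Sigma_j)\int\psi\,d\vol_{\Sigma_j}\Big|\leq Ce^{-cn}\norm{\psi}_{\Lip}.
\]
\end{enumerate}
Moreover, if $\dim T\geq1$, the admissible parameters with $\Sigma\neq\emptyset$ form a set of Lebesgue measure $0$.
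\end{mthm}

The weights in (b) are those of a finite Markov chain on the components of $\Sigma$. Some dependence on $d_\Sigma(x)$ is unavoidable in (a), because the walk needs a time of order $\log(1/d_\Sigma(x))$ to leave a neighborhood of $\Sigma$.

The main example is the family of \textbf{Wehler surfaces}, that is, of smooth surfaces of degree $(2,2,2)$ in $(\P^1)^3$. They form an open subset of $\P^{26}$. Here $\Gamma$ is generated by the involutions attached to the three projections onto $(\P^1)^2$.

\begin{mcor}\label{cor:B}
For Lebesgue almost every complex Wehler surface $X$, and every finitely supported $\nu$ generating $\Gamma$, there are $C,c>0$ such that
\[
\sup_{x\in X}\Big|\E\,\psi(\gamma_nx)-\int\psi\,d\vol_X\Big|\leq Ce^{-cn}\norm{\psi}_{\Lip}
\]
for all $n\geq 0$ and all Lipschitz functions $\psi$. For Lebesgue almost every real Wehler surface, $X(\R)$ is a union of components of $\Sigma$, and Assertions {\em (a)} and {\em (b)} of Theorem~\ref{thm:A} hold.
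\end{mcor}

In particular, on almost every complex Wehler surface, any point can be sent into any ball of radius $r<1/2$ by a word of length $O(\log(1/r))$. A volume count shows that this is optimal.

\subsection{A single surface}
We say that $x\in X$ is \textbf{separated} (for $\nu$) if there is $A>0$ such that
\begin{equation}\label{eq:sep}
\sup_{y\in X}\Prob\big(\dist(\gamma_nx,y)\leq e^{-An}\big)\leq e^{-n/A}\quad\text{for all large }n.
\end{equation}
The next result has no exceptional parameters.

\begin{mthm}\label{thm:C}
Let $(X,\Gamma)$ be admissible, and let $\nu$ be a finitely supported probability measure generating $\Gamma$. A point $x$ satisfies the relevant estimate {\em (a)} or {\em (b)} of Theorem~\ref{thm:A}, with constants depending on $x$, if and only if it is separated. The points which are not separated form a set of Hausdorff dimension $0$.
\end{mthm}

\begin{rem}
We do not know whether the exceptional sets in Theorems~\ref{thm:A} and~\ref{thm:C} can be taken empty. In particular, we do not exhibit an explicit surface on which the convergence is exponential from every point.
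\end{rem}

\subsection{Comments on the proofs}
We follow the three-step scheme of \cite{BFLM} and of B\'enard and He \cite{BH}. One shows that the law of $\gamma_nx$ has positive dimension, raises this dimension with a discretized projection theorem, and concludes with a spectral gap.

The closest earlier work is that of B\'enard and Zhang \cite{BZ}, who carried out this scheme for random diffeomorphisms under gap and pinching conditions. They obtain convergence without Ces\`aro averaging, but with no rate. As they explain, only their first step is not quantitative, and making it so without arithmetic input is an open question. They also leave complex surfaces for future work. For smooth initial densities, exponential convergence follows from the spectral gap of DeWitt and Dolgopyat \cite{DD}.

Our main contribution is to the first step. Even for a surface defined over a number field, the degree of $\gamma_n$ grows exponentially, so Liouville's inequality separates orbit points only at a doubly exponential scale. We argue instead on the total space $\cX$.

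Suppose that the walk expands \emph{all} tangent vectors of $\cX$, including those which are transverse to the fibers. Two nearby points of $\cX$ are then unlikely to fall simultaneously into two prescribed tiny balls. It follows that the non-separated points are very sparse in $\cX$ (Theorem~\ref{thm:sparse}, which holds for any smooth action). The outcome is reminiscent of the zero-dimensional exceptional sets in Hochman's work \cite{Ho}.

The obstruction to this expansion is a measurable, equivariant lift of a tangent vector of $T$. We exclude it with the cross-ratios of the elliptic fibrations preserved by parabolic elements: such a lift would annihilate all of them, so it would be holomorphic, and the deformation would be trivial. The idea of combining the shear of a parabolic element with Poincar\'e recurrence comes from \cite{CD3}.

The same cross-ratios show that, away from $\Sigma$, stable directions avoid the circles of $\P(T_xX)$. This is what the projection theorem requires in $\C^2$. When $\Sigma\neq\emptyset$ the gap condition of \cite{BZ} fails, so we give a complete proof of the second step, with a weight that blows up along $\Sigma$. Its principle is that of \cite{BH,BZ}.

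\subsection{Structure of the paper}
Section~\ref{sec:prelim} states the known results that we use. Section~\ref{sec:web} is devoted to cross-ratios, and Section~\ref{sec:exp} draws from it two expansion properties. The separation estimate is proved in Section~\ref{sec:sep} and the growth of dimension in Section~\ref{sec:dim}. The main results are established in Section~\ref{sec:end}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Throughout, $\cX\to T$, $\Gamma$ and $\nu$ are as in Theorem~\ref{thm:A}, and $X=X_t$ is an admissible fiber. The base $T$ may be a point. The image of $\nu$ under inversion is denoted by $\check\nu$. It satisfies the same hypotheses as $\nu$, and $\gamma_n^{-1}$ has law $\check\nu^{*n}$.

The constants $C,c>0$ may change from line to line. We fix $L\geq1$ such that, on the compact invariant set under consideration, $\norm{D\gamma_n^{\pm1}}\leq e^{Ln}$ for all $n$, and such that for large $n$ the first two derivatives of $\gamma_n^{\pm1}$ in exponential charts are at most $e^{Ln}$ on balls of radius $e^{-2Ln}$.

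We equip $X$ with a Hermitian metric which is real on $T\Sigma$ and for which $\abs{\Omega}=1$. To get one, complexify a Riemannian metric on $T\Sigma$, extend it, and rescale it conformally. Then $\abs{\det D\gamma}=1$ for all $\gamma\in\Gamma$. The Riemannian measures of $X$ and $\Sigma_j$ are proportional to $\vol_X$ and $\vol_{\Sigma_j}$, and the normal bundle of $\Sigma$ is $iT\Sigma$. The map $\xi\mapsto\Omega(\xi,\cdot)$ is an isometry from $TX$ to $T^*X$, equivariant up to scalars of modulus $1$.

\subsection{Uniform expansion}
Let $\Gamma$ act continuously on a compact metric space $Z$, and let $b\colon\Gamma\times Z\to\R$ be a continuous additive cocycle. We say that $b$ is \textbf{uniformly expanding} if $\inf_z\E\,b(\gamma_N,z)>0$ for some $N$. For an action on a vector bundle, this refers to the cocycle $\log(\abs{\gamma\xi}/\abs{\xi})$ on the projectivized bundle. The following criterion is classical.

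\begin{lem}\label{lem:criterion}
If $\int\E\,b(\gamma_1,z)\,dm(z)>0$ for every ergodic stationary probability measure $m$ on $Z$, then $b$ is uniformly expanding. If $b$ is uniformly expanding, then for every small $s>0$ there are $C,c>0$ such that $\E\,e^{-sb(\gamma_n,z)}\leq Ce^{-cn}$ for all $n$ and $z$.
\end{lem}

\begin{proof}
Suppose that $\E\,b(\gamma_n,z_n)\leq0$ for some $z_n$, for every $n$. A cluster value of $\frac1n\sum_{k<n}\nu^{*k}*\delta_{z_n}$ is stationary and has non-positive mean, and so does one of its ergodic components. For the second assertion, a Taylor expansion gives $\sup_z\E\,e^{-sb(\gamma_N,z)}<1$ for small $s$, and we iterate.
\end{proof}

\begin{thm}[Cantat--Dujardin, Roda]\label{thm:known}
Let $(X,\Gamma)$ be admissible.
\begin{enumerate}[\em (1)]
\item The ergodic invariant probability measures are $\vol_X$ and the averages of the $\vol_{\Sigma_j}$ over the $\Gamma$-orbits of components of $\Sigma$.
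\item The walk is uniformly expanding on $TX$.
\item Every $\nu$-stationary probability measure on $X$ is $\Gamma$-invariant.
\end{enumerate}
\end{thm}

Assertion (1) is in \cite[Cor.~B, Thm.~E, \S4.6 and \S8.3]{CD1}. Assertion (2) is a special case of the criterion of \cite{CD3} (see also \cite[Thm.~1.21]{CD4}): for a non-elementary group with parabolic elements on a K3 surface, uniform expansion holds if there is no invariant curve and every finite orbit is uniformly expanding. The main theorem of \cite{R} says that, for a finitely supported $\nu$ generating a non-elementary group with no invariant curve, every ergodic stationary measure with exponents $\lambda^+>0>\lambda^-$ and $\lambda^++\lambda^-\geq0$ is invariant. Here $\lambda^+>0$ by (2) and $\lambda^++\lambda^-=0$, whence (3).

Note that the measures in (1) give no mass to algebraic curves. From now on $s>0$ is a small fixed exponent. By (2),
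\begin{equation}\label{eq:UE}
\E\,\abs{D\gamma_n\xi}^{-s}\leq Ce^{-cn}\abs{\xi}^{-s}\qquad(\xi\in TX,\ \xi\neq0),
\end{equation}
and likewise with $2s$ in place of $s$. We also have
\begin{align}
\E\,d_\Sigma(\gamma_nx)^{-s}&\leq C\big(1+e^{-cn}d_\Sigma(x)^{-s}\big),\label{eq:M1}\\
\E\,\dist(\gamma_nx,\gamma_ny)^{-s}&\leq C\big(1+e^{-cn}\dist(x,y)^{-s}\big).\label{eq:M2}
\end{align}
Indeed, fix $N$ for which the factor $Ce^{-cN}$ in \eqref{eq:UE} is at most $1/4$. By linearization, $N$ steps of the walk divide the expectation of $d_\Sigma^{-s}$ by at least $2$ near $\Sigma$, and leave it bounded elsewhere. Iterating gives \eqref{eq:M1}. The same argument near the diagonal gives \eqref{eq:M2}.

\subsection{Parabolic elements in families}\label{par:twists}
We refer to \cite[\S3]{CD1} for the case of a single surface. A parabolic element $g\in\Gamma$ preserves a unique elliptic fibration $\pi\colon X\to\P^1$. Let $\cP$ be the set of these fibrations. It is countable, $\Gamma$-invariant, and infinite because $\Gamma$ is non-elementary.

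The class of the fibers of $\pi$ is determined by the action of $g$ on cohomology. So it is the class of an elliptic pencil on every $X_{t'}$, and $h^0=2$ for all $t'$. By Grauert's theorem, $\pi$ extends to a holomorphic map on a neighborhood of $X$ in $\cX$. The action of $g$ on the base has finite order for each $t'$ and depends holomorphically on $t'$, so this order is constant. After replacing $g$ by an iterate, it acts by translation on all smooth fibers of $(p,\pi)$.

Near a smooth fiber of $\pi$ in $X$, choose a local section of $(p,\pi)$ and a basis of the homology of the fibers. We get real analytic coordinates $(t',w,\vartheta)\in T\times\P^1\times\R^2/\Z^2$ in which
\[
g(t',w,\vartheta)=(t',w,\vartheta+R(t',w)).
\]
By \cite[\S3.4]{CD1}, the real linear map $\partial_wR(t,w)$ is invertible except at isolated values of $w$. In these coordinates, for $\xi\in T\cX$,
\begin{equation}\label{eq:shear}
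Dg^n(\xi)=\xi+n\,a(\xi),\qquad a(\xi)=\big(0,0,dR(dp(\xi),d\pi(\xi))\big).
\end{equation}

\section{The web of invariant fibrations}\label{sec:web}

\subsection{Cross-ratios}
For distinct $\pi_1,\dots,\pi_4\in\cP$, set
\[
[\pi_1,\pi_2;\pi_3,\pi_4]=\frac{(d\pi_1\wedge d\pi_3)(d\pi_2\wedge d\pi_4)}{(d\pi_1\wedge d\pi_4)(d\pi_2\wedge d\pi_3)},
\]
where the differentials are taken along the fibers of $p$. This is the cross-ratio of the four tangent lines. It does not depend on the coordinates on the bases, so it is a meromorphic function on $\cX$. It is holomorphic at a general point of $X$, and its restriction to $X$ is not identically $1$. Let $\Phi$ be the countable set of these functions. It is invariant under composition with elements of $\Gamma$.

\begin{lem}\label{lem:indep}
Two elements of $\Phi$ have algebraically independent restrictions to $X$.
\end{lem}

\begin{proof}
The points of $X$ at which no three elements of $\cP$ are pairwise transverse form a proper invariant algebraic subset. So there is no such point.

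Fix $\pi_1\neq\pi_2$ in $\cP$, and let $L_1,L_2\subset TX$ be the saturated invertible subsheaves tangent to their fibers. The tangent bundle of a K3 surface is stable, hence it is not a sum of two line bundles. Thus the determinant of $L_1\oplus L_2\to TX$ vanishes along a curve. At a general point $x$ of this curve, $L_1$ and $L_2$ define the same line. By the first paragraph, two fibrations $\pi_3,\pi_4\in\cP$ are transverse to this line and to each other at $x$. Then $[\pi_1,\pi_2;\pi_3,\pi_4]|_X$ takes the value $1$ at $x$, so it is not constant.

Suppose that $\Phi|_X$ generates a field of transcendence degree $1$. Its algebraic closure in $\C(X)$ defines a rational map onto a curve, whose fibers are permuted by $\Gamma$. The indeterminacy set is finite and invariant, hence empty. Then $\Gamma$ fixes the isotropic class of the fibers, which is impossible for a non-elementary group.
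\end{proof}

\begin{lem}\label{lem:webrigid}
Let $v\in T_tT$ be non-zero. Consider the points $x\in X$ at which some $\xi\in T_x\cX$ satisfies $dp(\xi)=v$ and $d\varphi(\xi)=0$ for all $\varphi\in\Phi$ that are holomorphic at $x$. This set is not Zariski dense in $X$.
\end{lem}

\begin{proof}
Take $\varphi_1,\varphi_2$ as in Lemma~\ref{lem:indep}. The equations $dp(\Xi)=v$ and $d\varphi_1(\Xi)=d\varphi_2(\Xi)=0$ define a unique meromorphic section $\Xi$ of $T\cX|_X$. If the set is Zariski dense, then $d\varphi(\Xi)$ vanishes identically for every $\varphi\in\Phi$. Since $\Phi$ is invariant, uniqueness shows that $\Xi$ is invariant. Its polar set is invariant too, hence empty. So $v$ has a holomorphic lift along $X$, which means that its Kodaira--Spencer class vanishes. This contradicts effectivity.
\end{proof}

\subsection{Equivariant Hermitian forms}
If $H$ is a Hermitian form on $T_xX$, we set $\gamma_*H=H\circ D\gamma^{-1}$, a form on $T_{\gamma x}X$. We write $H(\xi)$ for $H(\xi,\xi)$.

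\begin{lem}\label{lem:herm}
\begin{enumerate}[\em (1)]
\item There is no measurable field of non-degenerate Hermitian forms $H_x$ such that $\gamma_*H_x=\pm H_{\gamma x}$ for all $\gamma\in\Gamma$ and $\vol_X$-almost all $x$.
\item For every $\pi\in\cP$ and almost every $x\in\Sigma$, the intersection $T_x\Sigma\cap\ker d\pi$ is a real line. Every $\varphi\in\Phi$ is real at the points of $\Sigma$ where it is holomorphic.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mu$ be an ergodic invariant measure and $(H_x)$ such a field for $\mu$. Take $g$ and $\pi$ as in \S\ref{par:twists}. For $\mu$-almost every $x$, the fiber through $x$ is smooth and $\partial_wR$ is invertible there. By Poincar\'e recurrence, $\norm{H_{g^nx}}$ is bounded along a subsequence. By \eqref{eq:shear}, for a constant vector $\xi$ tangent to $X$,
\[
H_{g^nx}(\xi)=\pm H_x(\xi-n\,a(\xi))=\pm n^2H_x(a(\xi))+O(n).
\]
Hence $H_x$ vanishes on $\ker d\pi$. The isotropic lines of $H_x$ therefore form a circle in $\P(T_xX)$ that contains the directions of all $\pi\in\cP$. So every $\varphi\in\Phi$ is real $\mu$-almost everywhere.

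If $\mu=\vol_X$, this forces $\Phi|_X$ to consist of constants, contradicting Lemma~\ref{lem:indep}. On $\Sigma$, we apply the argument to the form of determinant $-1$ that vanishes on $T_x\Sigma$. It is unique up to sign, hence equivariant, and its isotropic lines are those which meet $T_x\Sigma$ non-trivially.
\end{proof}

\subsection{Equivariant lifts}

\begin{pro}\label{pro:nolift}
Let $\mu$ be an ergodic invariant probability measure on $X$, and let $v\in T_tT$ be non-zero. There is no measurable field $\Xi(x)\in T_x\cX$ such that $dp(\Xi)=v$ and $D\gamma(\Xi(x))=\Xi(\gamma x)$ for all $\gamma\in\Gamma$ and $\mu$-almost all $x$.
\end{pro}

\begin{proof}
Suppose that $\Xi$ exists. Let $Y$ be the support of $\mu$: it is $X$ or a union of components of $\Sigma$.

\smallskip
\noindent\textbf{Step 1.--} \emph{For every $\pi\in\cP$, we have $d\pi(\Xi)=V_\pi\circ\pi$ almost everywhere, where $V_\pi$ is a vector field which is real analytic outside a closed countable subset of $\P^1$.}

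By recurrence, $\abs{\Xi(g^nx)}$ is bounded along a subsequence for almost every $x$. By \eqref{eq:shear}, $dR(v,d\pi(\Xi))=0$. So we can take $V_\pi=-(\partial_wR)^{-1}\partial_{t'}R(v)$.

\smallskip
\noindent\textbf{Step 2.--} \emph{For every $\varphi\in\Phi$, we have $d\varphi(\Xi)=0$ almost everywhere.}

Write $\varphi=[\pi_1,\pi_2;\pi_3,\pi_4]$ and $V_i=V_{\pi_i}$. We work near a $\mu$-generic point, where the four fibrations are pairwise transverse and the $V_i\circ\pi_i$ are analytic. Use $(p,w_1,w_2)=(p,\pi_1,\pi_2)$ as holomorphic coordinates on $\cX$. By Step 1, $\Xi$ agrees almost everywhere with the real analytic field
\[
\Xi'=\partial_v+V_1(w_1)\partial_{w_1}+V_2(w_2)\partial_{w_2}.
\]
Let $F$ be $\pi_3$ or $\pi_4$, with partial derivatives $F_1=\partial_{w_1}F$ and $F_2=\partial_{w_2}F$. By Step 1 and continuity,
\[
\partial_vF+V_1F_1+V_2F_2=V_F\circ F\quad\text{along }Y.
\]
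Differentiate this identity along a non-zero vector $\zeta=(\zeta_1,\zeta_2)\in T_xY\cap\ker dF$. Such a vector exists by Lemma~\ref{lem:herm}(2). The derivative of the right-hand side vanishes, so
\[
\zeta_1\,\Xi'F_1+\zeta_2\,\Xi'F_2+F_1\,dV_1(\zeta_1)+F_2\,dV_2(\zeta_2)=0.
\]
Dividing by $F_1\zeta_1=-F_2\zeta_2\neq0$, we obtain
\begin{equation}\label{eq:slope}
\Xi'\log\frac{F_1}{F_2}=\frac{dV_2(\zeta_2)}{\zeta_2}-\frac{dV_1(\zeta_1)}{\zeta_1}.
\end{equation}

If $Y\subset\Sigma$, then $\zeta_k$ lies on the real line $d\pi_k(T_x\Sigma)$, so the right-hand side does not depend on $F$. If $Y=X$, average \eqref{eq:slope} over $\zeta$ and $i\zeta$. The right-hand side becomes $\partial V_2/\partial w_2-\partial V_1/\partial w_1$, which does not depend on $F$ either. Now $\varphi$ is the quotient of the slopes $F_1/F_2$ of $\pi_4$ and $\pi_3$. Thus $\Xi'\varphi=0$.

\smallskip
Since $\Phi$ is countable and sets of full $\mu$-measure are Zariski dense, Step 2 contradicts Lemma~\ref{lem:webrigid}.
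\end{proof}

\subsection{Invariant real surfaces are exceptional}

\begin{pro}\label{pro:noreal}
If $\dim T\geq1$, the set of admissible parameters $t$ whose surface $\Sigma_t$ is non-empty has Lebesgue measure $0$.
\end{pro}

\begin{proof}
Let $t$ be such a parameter. Since $\Sigma_t$ is Zariski dense, Lemma~\ref{lem:indep} gives $\varphi_1,\varphi_2\in\Phi$ and a point of $\Sigma_t$ near which $(p,\varphi_1,\varphi_2)$ is a chart. We may take this chart in a fixed countable collection, with image a product $T'\times D_1\times D_2$ of a ball and two disks. By Lemma~\ref{lem:herm}(2), in this chart $\Sigma_t$ contains $\{t\}\times I$ for some rectangle $I\subset\R^2$ with rational vertices.

Suppose that the proposition fails. Then the same chart and the same rectangle serve for a set $T''$ of parameters which is not of measure $0$. Write any $\varphi\in\Phi$ as a quotient $f_1/f_2$ of holomorphic functions in the chart. The real analytic function $\mathrm{Im}(f_1\overline{f_2})$ vanishes on $T''\times I$, hence on $T'\times I$. A real valued meromorphic function on $T'$ is constant. So the derivatives of $\varphi$ along $T'$ vanish on $T'\times I$, and therefore on the whole chart. For $t\in T''$, this contradicts Lemma~\ref{lem:webrigid}.
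\end{proof}

\section{Two expansion properties}\label{sec:exp}

We shall use the following observation twice. Let $m$ be a stationary probability measure on a $\Gamma$-equivariant bundle over $X$, with projection $\mu$ and conditional measures $m_x$. Choose $x$ with law $\mu$, then two points $q,q'$ independently with law $m_x$, all this independently of the walk. Both $\gamma_nq$ and $\gamma_nq'$ have law $m$, so these two sequences are \textbf{tight}.

If this forces $q=q'$ almost surely, then $m$ is carried by the graph of a measurable section. By stationarity, this section is equivariant under the support of $\nu$. Since $\mu$ is invariant (Theorem~\ref{thm:known}), it is equivariant under $\Gamma$.

\subsection{Directions of deformation}

\begin{pro}\label{pro:total}
There is a compact neighborhood $T_0$ of $t$ such that $\nu$ and $\check\nu$ are uniformly expanding on the restriction of $T\cX$ to $p^{-1}(T_0)$.
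\end{pro}

\begin{proof}
By continuity and symmetry, it suffices to treat $\nu$ on $T\cX|_X$. Let $m$ be an ergodic stationary measure on $\P(T\cX|_X)$. If it is carried by $\P(TX)$, its mean is positive by Theorem~\ref{thm:known}(2). By Lemma~\ref{lem:criterion}, it remains to exclude the other case.

In that case the invariant function $[\xi]\mapsto[dp(\xi)]$ is $m$-almost surely equal to a constant $[v]$. So $m$ defines a stationary probability measure on the affine bundle $\{\xi\,;\,dp(\xi)=v\}$. With $q,q'$ as above, the vector $q-q'$ is tangent to $X$ and the sequence $D\gamma_n(q-q')$ is tight. By \eqref{eq:UE}, $q=q'$ almost surely. We get an equivariant lift of $v$, contradicting Proposition~\ref{pro:nolift}.
\end{proof}

\subsection{Hermitian forms}

\begin{pro}\label{pro:herm}
For every $x\in X\setminus\Sigma$ and every Hermitian form $H$ of norm $1$ on $T_xX$,
\[
\E\,\norm{(\gamma_n)_*H}^{-s}\leq Ce^{-cn}d_\Sigma(x)^{-s}.
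\]
If $H$ is degenerate, this holds for every $x\in X$ without the factor $d_\Sigma(x)^{-s}$.
\end{pro}

\begin{proof}
A degenerate form is $\pm\abs{\Omega(\xi,\cdot)}^2$ for some vector $\xi$, and then $\norm{\gamma_*H}=\abs{D\gamma\,\xi}^2$. So the last assertion follows from \eqref{eq:UE}.

Let $\widehat X$ be the real oriented blow-up of $X$ along $\Sigma$. Its boundary is the unit normal bundle of $\Sigma$, and $\Gamma$ acts on it. Let $Z\to\widehat X$ be the pull-back of the projectivized bundle of Hermitian forms. Consider the cocycles
\[
b_1=\log\frac{\norm{\gamma_*H}}{\norm{H}},\qquad b_2=\log\frac{d_\Sigma(\gamma x)}{d_\Sigma(x)}.
\]
Both extend continuously to $Z$. At a unit normal vector $\xi$, we have $b_2=\log\abs{D\gamma\,\xi}$. Since $d_\Sigma\leq1$, it is enough to show that $b_1+b_2$ is uniformly expanding. Let $m$ be an ergodic stationary measure on $Z$.

If $m$ is carried by degenerate forms, $b_1$ has positive mean. Otherwise its mean is non-negative, because $\norm{\gamma_*H}\geq\abs{\det H}^{1/2}$. If $m$ lies over the boundary, $b_2$ has positive mean by Theorem~\ref{thm:known}(2), and we are done. If not, $m$ projects to $\vol_X$, and $b_2$ has mean $0$ because $\log d_\Sigma$ is integrable. So it remains to exclude that $m$ projects to $\vol_X$ and is carried by non-degenerate forms.

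In that case, view $m$ as a stationary measure on $\{\abs{\det H}=1\}/\pm1$. Let $\pm H$ and $\pm H'$ be conditionally independent, and define $S\in\mathrm{End}(T_xX)$ by $H'(\cdot,\cdot)=H(S\,\cdot,\cdot)$. The sequence $D\gamma_n\,S\,D\gamma_n^{-1}$ is tight. If the traceless part of $S$ is non-zero, it can be written as
\[
\Omega(\xi,\cdot)\,\xi'+\Omega(\xi',\cdot)\,\xi
\]
for non-zero vectors $\xi,\xi'$. The norm of its conjugate by $D\gamma_n$ is comparable to $\abs{D\gamma_n\xi}\abs{D\gamma_n\xi'}$, which tends to infinity in probability by \eqref{eq:UE}. So $S$ is scalar, and $H'=\pm H$ almost surely. We get an equivariant field, contradicting Lemma~\ref{lem:herm}(1).
\end{proof}

\subsection{Non-concentration of the singular directions}
Set $\sigma(\gamma,x)=\norm{D_x\gamma}$. The singular values of $D_x\gamma$ are $\sigma^{\pm1}$. Choose a unit vector $e(\gamma,x)$ whose image has norm $\sigma^{-1}$. When $x\in\Sigma$, we choose it in $T_x\Sigma$.

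\begin{lem}\label{lem:nonconc}
Let $H$ be a Hermitian form of norm $1$ at $x$. Assume that $\E\norm{(\gamma_k)_*H}^{-s}\leq\Lambda e^{-ck}$ for all $k$, with $\Lambda\geq1$. Then, for all $n\geq0$ and $r>0$,
\[
\Prob\big(\abs{H(e(\gamma_n,x))}\leq r\big)\leq C\Lambda\,(r^{c'}+e^{-c'n}),
\]
where $C,c'>0$ depend only on $c$, $s$ and $L$.
\end{lem}

\begin{proof}
Write $\sigma_k=\sigma(\gamma_k,x)$, $e_k=e(\gamma_k,x)$ and $H_k=(\gamma_k)_*H$. In bases of singular vectors, we see that $\norm{H_k}\leq\sigma_k^2\abs{H(e_k)}+2$. So, if $\norm{H_k}\geq4$,
\begin{equation}\label{eq:Hk}
\abs{H(e_k)}\geq\tfrac12\sigma_k^{-2}\norm{H_k}.
\end{equation}
Since $\abs{D\gamma_k\,e_{k+1}}\leq e^{2L}\sigma_k^{-1}$, the component of $e_{k+1}$ orthogonal to $e_k$ has norm at most $e^{2L}\sigma_k^{-2}$. Hence $\abs{H(e_{k+1})-H(e_k)}\leq4e^{2L}\sigma_k^{-2}$, and \eqref{eq:Hk} gives
\[
\abs{H(e_{k+1})}\geq\big(1-8e^{2L}\norm{H_k}^{-1}\big)\abs{H(e_k)}.
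\]
By Markov's inequality, outside an event of probability $C\Lambda e^{-cj/2}$ we have $\norm{H_k}\geq e^{ck/2s}$ for all $k\geq j$. If $j$ is large and $n\geq j$, we then obtain
\[
\abs{H(e_n)}\geq\tfrac12\abs{H(e_j)}>\sigma_j^{-2}\geq e^{-2Lj}.
\]
We conclude by taking $j=\min(n,\lfloor\log(1/r)/2L\rfloor)$. When this integer is not large, the bound is trivial after increasing $C$.
\end{proof}

From now on, $Y$ denotes either $X$ or $\Sigma$, and $2d$ is its real dimension. We set $W=d_\Sigma^{-s}$ if $Y=X$, and $W=1$ if $Y=\Sigma$. For $y\in Y$, the singular values of the real linear map $D_y\gamma|_{T_yY}$ are $\sigma^{\pm1}$, each with multiplicity $d$. Let $V(\gamma,y)\subset T_yY$ be the most expanded real $d$-plane. It is the orthogonal complement of $\C e(\gamma,y)$ if $Y=X$, and of $\R e(\gamma,y)$ if $Y=\Sigma$.

For $d$-planes $V,U$ in a Euclidean space of dimension $2d$, let $d_\angle(V,U)$ be the absolute value of the determinant of the union of orthonormal bases of $V$ and $U$.

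\begin{cor}\label{cor:nonconc}
There are $C,c,\kappa>0$ such that, for all $y\in Y$ and $n\geq0$:
\begin{enumerate}[\em (1)]
\item $\Prob(\sigma(\gamma_n,y)\leq e^{cn})\leq Ce^{-cn}$;
\item $\Prob\big(d_\angle(V(\gamma_n,y),U)\leq r\big)\leq CW(y)r^\kappa$ for all real $d$-planes $U\subset T_yY$ and $r\geq e^{-2Ln}$;
\item $\E\,W(\gamma_ny)\leq C(1+e^{-cn}W(y))$.
\end{enumerate}
\end{cor}

\begin{proof}
Assertions (1) and (3) follow from \eqref{eq:UE} and \eqref{eq:M1}. For (2), write $e=e(\gamma_n,y)$.

If $Y=X$ and $(u_1,u_2)$ is an orthonormal basis of $U$, then $d_\angle(V,U)=\abs{H_U(e)}$, where $H_U(\xi)=\mathrm{Im}(\langle u_1,\xi\rangle\langle\xi,u_2\rangle)$. This Hermitian form is non-zero, so by compactness its norm is bounded below. If $Y=\Sigma$ and $U=\R u$ with $\abs{u}=1$, then $d_\angle(V,U)^2=\abs{\langle u,e\rangle}^2$ is the value at $e$ of a degenerate form. In both cases, we apply Proposition~\ref{pro:herm} and Lemma~\ref{lem:nonconc}.
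\end{proof}

\section{Separation of orbits}\label{sec:sep}

The result of this section does not use the complex structure.

\begin{thm}\label{thm:sparse}
Let $\Gamma$ act smoothly on a Riemannian manifold $M$, preserving a compact set $K$. Assume that $\nu$ and $\check\nu$ are uniformly expanding on $TM|_K$. There are $\e,D>0$ such that, for every $A\geq10L$ and all large $n$, the set
\[
B_n(A)=\big\{z\in K\,;\ \exists\,y\in K,\ \Prob(\dist(\gamma_nz,y)\leq e^{-An})\geq e^{-\e n}\big\}
\]
can be covered by $e^{Dn}$ balls of radius $r_n=2e^{(L-A)n}$.

Consequently, for every Lipschitz map $p$ defined on $K$, the set
\[
\bigcap_{A\geq 10L}\ \limsup_{n\to\infty}\ p(B_n(A))
\]
has Hausdorff dimension $0$.
\end{thm}

The point is that $D$ does not depend on $A$.

\begin{proof}
Let $z\neq z'$ be points of $K$ with $\dist(z,z')\leq e^{-3Ln}$, and write $z'=\exp_z\xi$. By Taylor's formula, $\dist(\gamma_nz,\gamma_nz')\geq\abs{D\gamma_n\xi}-\abs{\xi}$, and similarly for $\gamma_n^{-1}$. By Lemma~\ref{lem:criterion} and Markov's inequality, there is $\e>0$ such that, for large $n$ and for both signs,
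\begin{equation}\label{eq:twopoint}
\Prob\big(\dist(\gamma_n^{\pm1}z,\gamma_n^{\pm1}z')\leq2\,\dist(z,z')\big)\leq e^{-3\e n}.
\end{equation}

Let $z_1,\dots,z_k\in B_n(A)$ satisfy $r_n<\dist(z_i,z_j)\leq e^{-5Ln}$ for $i\neq j$. Let $y_i$ be the corresponding centers, and let $E_i$ be the event $\{\dist(\gamma_nz_i,y_i)\leq e^{-An}\}$. We claim that
\begin{equation}\label{eq:disjoint}
\Prob(E_i\cap E_j)\leq e^{-3\e n}\qquad(i\neq j).
\end{equation}
We may assume that $E_i\cap E_j\neq\emptyset$, which implies $\dist(y_i,y_j)\leq e^{-3Ln}$. There are two cases.
\begin{itemize}
\item If $\dist(y_i,y_j)\leq\dist(z_i,z_j)$, then on $E_i\cap E_j$
\[
\dist(\gamma_nz_i,\gamma_nz_j)\leq\dist(y_i,y_j)+2e^{-An}\leq2\,\dist(z_i,z_j).
\]
\item If $\dist(y_i,y_j)>\dist(z_i,z_j)$, then on $E_i\cap E_j$
\[
\dist(\gamma_n^{-1}y_i,\gamma_n^{-1}y_j)\leq\dist(z_i,z_j)+r_n\leq2\,\dist(y_i,y_j).
\]
\end{itemize}
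The points $z_i$ and $y_i$ are not random, so in both cases \eqref{eq:twopoint} gives \eqref{eq:disjoint}.

Put $S=\sum_i\Prob(E_i)\geq ke^{-\e n}$. Then
\[
S^2\leq\E\Big(\sum_i\mathbf 1_{E_i}\Big)^2\leq S+k^2e^{-3\e n}\leq S+S^2e^{-\e n}.
\]
For large $n$ this gives $S\leq2$, hence $k\leq2e^{\e n}$. So every subset of $B_n(A)$ of diameter at most $e^{-5Ln}$ is covered by $2e^{\e n}$ closed balls of radius $r_n$. Since $K$ is covered by $Ce^{5Ln\dim M}$ sets of this diameter, the first assertion follows.

It implies that $\limsup_np(B_n(A))$ has dimension at most $D/(A-L)$, and we let $A$ tend to infinity.
\end{proof}

\section{Growth of dimension}\label{sec:dim}

\subsection{The projection theorem}
We denote by $N_\theta$ the covering number at scale $\theta$, and by $\pr_V$ the orthogonal projection onto $V$. The following is the case $(n,m)=(2d,d)$ of \cite[Thm.~1]{He}. For $d=1$ it is due to Bourgain \cite{Bo}.

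\begin{thm}[Bourgain, He]\label{thm:He}
Given $0<\alpha<2d$ and $\kappa>0$, there is $\e_0>0$ such that the following holds for small $\theta$. Let $F$ be a subset of the unit ball of $\R^{2d}$ and $V$ a random $d$-plane. Assume that $N_\theta(F)\geq\theta^{-\alpha+\e_0}$ and that, for all $r\geq\theta$, all points $z$ and all $d$-planes $U$,
\[
N_\theta(F\cap B(z,r))\leq\theta^{-\e_0}r^\kappa N_\theta(F),\qquad\Prob(d_\angle(V,U)\leq r)\leq\theta^{-\e_0}r^\kappa.
\]
Then, with probability at least $1-\theta^{\e_0}$, every $F'\subset F$ with $N_\theta(F')\geq\theta^{\e_0}N_\theta(F)$ satisfies $N_\theta(\pr_VF')\geq\theta^{-\alpha/2-\e_0}$.
\end{thm}

We need a version for measures, with an error proportional to the total mass.

\begin{lem}\label{lem:proj}
Given $0<\alpha<2d$ and $\kappa>0$, there is $\e>0$ such that the following holds for small $\theta$. Let $\lambda$ be a measure of mass $\mathsf m$ on the unit ball of $\R^{2d}$ and $V$ a random $d$-plane. Assume that, for all $r\in[\theta,1]$, all $z$ and all $U$,
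\[
\lambda(B(z,r))\leq\theta^{-\e}r^\alpha,\qquad\Prob(d_\angle(V,U)\leq r)\leq\theta^{-\e}r^\kappa.
\]
Let $G_V$ be the set of points $z$ such that the tube $\{z'\,;\,\abs{\pr_V(z'-z)}\leq\theta\}$ has mass greater than $\theta^{\alpha/2+\e}$. Then $\E\,\lambda(G_V)\leq\theta^\e\mathsf m$.
\end{lem}

\begin{proof}
We may assume $\kappa\leq\min(1,\alpha)$. Take $\e_0<1$ as in Theorem~\ref{thm:He}, and set $\e_1=\e_0/10$ and $\e=\kappa\e_1/100$. We have $\mathsf m\leq\theta^{-\e}$. Counting disjoint tubes gives
\begin{equation}\label{eq:tubes}
N_\theta(\pr_VG_V)\leq C\,\mathsf m\,\theta^{-\alpha/2-\e}.
\end{equation}

\smallskip
\noindent\textbf{Case 1: $\mathsf m\geq\theta^{\e_1}$.} Cut $\R^{2d}$ into cubes of side $\theta$. Those of mass at most $\theta^{2d+1}$ have total mass at most $C\theta$. Sort the others into $O(\log(1/\theta))$ classes, the $i$-th class consisting of the cubes whose mass is in $(2^{-i-1},2^{-i}]$. Discard the classes of total mass at most $\theta^{2\e_1}$.

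Consider a remaining class, of mass $\mathsf m_i$, and let $F$ consist of one point of the unit ball in each of its cubes. Then $N_\theta(F)$ is comparable to $2^i\mathsf m_i$, and $2^{-i}\leq C\theta^{\alpha-\e}$. So $N_\theta(F)\geq\theta^{-\alpha+\e_0}$, and
\[
N_\theta(F\cap B(z,r))\leq C2^i\theta^{-\e}r^\alpha\leq\theta^{-\e_0}r^\alpha N_\theta(F).
\]
Thus Theorem~\ref{thm:He} applies to $F$. Let $F'\subset F$ correspond to the cubes that meet $G_V$. By \eqref{eq:tubes}, $N_\theta(\pr_VF')\leq C\theta^{-\alpha/2-2\e}<\theta^{-\alpha/2-\e_0}$. So, outside an event of probability $\theta^{\e_0}$, these cubes have total mass at most $C\theta^{\e_0}\mathsf m_i$. Summing over the classes,
\[
\E\,\lambda(G_V)\leq C\theta^{\e_0}\mathsf m+C\theta^{2\e_1}\log(1/\theta)\leq\theta^\e\mathsf m.
\]

\smallskip
\noindent\textbf{Case 2: $\mathsf m<\theta^{\e_1}$.} Let $V'$ be an independent copy of $V$, and put $\beta=\e_1/10$. With probability at least $1-\theta^{\kappa\beta-\e}$, we have $d_\angle(V,V')>\theta^\beta$. In that case the intersection of a tube for $V$ and a tube for $V'$ has diameter at most $C\theta^{1-\beta}$, hence mass at most $C\theta^{\alpha-\e-4\beta}$. By \eqref{eq:tubes},
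\[
\lambda(G_V\cap G_{V'})\leq C\,\mathsf m^2\theta^{-3\e-4\beta}\leq\theta^{\e_1/2}\mathsf m.
\]
The Cauchy--Schwarz inequality now gives
\[
\big(\E\,\lambda(G_V)\big)^2\leq\mathsf m\;\E\,\lambda(G_V\cap G_{V'})\leq\mathsf m^2\big(\theta^{\e_1/2}+\theta^{\kappa\beta-\e}\big)\leq\theta^{2\e}\mathsf m^2.\qedhere
\]
\end{proof}

\subsection{From positive dimension to almost full dimension}
Let $\cM$ be a set of probability measures on $Y$. For $\mu_0\in\cM$, write $\mu_n=\nu^{*n}*\mu_0$. We say that $\cM$ has \textbf{dimension at least $\alpha$} if there are $A,\tau,\delta_0>0$ with the following property: for all $\mu_0\in\cM$, $\delta\leq\delta_0$ and $n\geq A\log(1/\delta)$, there is a measure $\mu'\leq\mu_n$ of mass at least $1-\delta^\tau$ that gives mass at most $\delta^\alpha$ to every ball of radius $\delta$.

\begin{pro}\label{pro:dim}
Assume that $\sup_{\mu_0\in\cM}\int W\,d\mu_0<\infty$, and that $\cM$ has dimension at least $\alpha_0$ for some $\alpha_0>0$. Then $\cM$ has dimension at least $\alpha$ for every $\alpha<2d$.
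\end{pro}

\begin{proof}
Let $\alpha$ be the supremum of the valid exponents, and suppose that $\alpha<2d$. Take $c,\kappa$ from Corollary~\ref{cor:nonconc}, and $\e$ from Lemma~\ref{lem:proj}. Set
\[
c_1=\frac{c}{20L},\qquad\e'=\frac{c_1\e}{2},\qquad\eta=\frac13\min(\e',\alpha).
\]
We shall show that $\cM$ has dimension at least $\alpha+\e'$, which is a contradiction. Below, $\delta$ is small and all estimates are uniform in $\mu_0\in\cM$.

\smallskip
\noindent\textbf{Step 1.--} \emph{Truncation.} The set $\cM$ has dimension at least $\alpha-\eta$, with some constant $A$. Let $n\geq2A\log(1/\delta)$. For each dyadic radius in $[\delta^2,2\delta^{1/2}]$, the definition provides a measure $\mu'\leq\mu_n$. Let $\mu$ be the minimum of these measures, restricted to $\{W\leq\delta^{-\eta}\}$. By Corollary~\ref{cor:nonconc}(3), $\mu$ has mass at least $1-\delta^{\tau_1}$ for some $\tau_1>0$. Moreover,
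\begin{equation}\label{eq:frostman}
\mu(B(y,r))\leq\delta^{-3\eta}r^\alpha\qquad\text{for }y\in Y\text{ and }r\in[\delta^2,\delta^{1/2}].
\end{equation}

Set $\ell=\lfloor\log(1/\delta)/20L\rfloor$, so that $e^{L\ell}\leq\delta^{-1/20}$, and let $\gamma$ have law $\nu^{*\ell}$. Call $y$ \textbf{heavy} for $\gamma$ if $\mu(\gamma^{-1}B(\gamma y,2\delta))>\delta^{\alpha+\e'}$. We claim that, for some $\tau_2>0$,
\begin{equation}\label{eq:heavy}
\E\,\mu\{y\,;\ y\text{ is heavy for }\gamma\}\leq\delta^{\tau_2}.
\end{equation}
Granting this, restrict $\mu$ to the points which are not heavy, push it forward by $\gamma$, and average over $\gamma$. The resulting measure is at most $\mu_{n+\ell}$, has mass at least $1-\delta^{\tau_1}-\delta^{\tau_2}$, and gives mass at most $\delta^{\alpha+\e'}$ to every ball of radius $\delta$. This is the desired conclusion.

\smallskip
\noindent\textbf{Step 2.--} \emph{Linearization.} By Corollary~\ref{cor:nonconc}(1), the pairs $(\gamma,y)$ with $\sigma(\gamma,y)\leq e^{c\ell}$ contribute at most $Ce^{-c\ell}$ to \eqref{eq:heavy}. So fix an integer $j$ with $e^{c\ell}/2\leq2^j\leq e^{L\ell}$, and consider the pairs for which $2^j\leq\sigma(\gamma,y)<2^{j+1}$. Put
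\[
\rho=2^{j+3}\delta,\qquad\theta=2^{-2j}.
\]
Then $\rho\leq8\delta^{19/20}$ and $e^{-2L\ell}\leq\theta\leq\delta^{c_1}$. In particular $\theta^{-\e}\geq\delta^{-2\e'}\geq\delta^{-6\eta}$.

Choose a maximal $\rho$-separated subset of the support of $\mu$. The balls of radius $\rho$ around its points cover this support, and the balls of radius $2\rho$ have bounded overlap. Let $o$ be one of these points, and work in the exponential chart at $o$.

Let $y\in B(o,\rho)$ be as above, and let $y'\in\gamma^{-1}B(\gamma y,2\delta)$. Both points are at distance $O(\delta^{19/20})$ from $o$. Hence $\abs{\sigma(\gamma,o)-\sigma(\gamma,y)}\leq1$, and Taylor's formula gives
\[
\abs{D_o\gamma\,(y'-y)}\leq2\delta+o(\delta)+O(\delta^{-1/20}\delta^{19/10})\leq3\delta.
\]
With $V=V(\gamma,o)$, it follows that
\begin{equation}\label{eq:tube}
\abs{y'-y}\leq3\delta(2^{j+1}+1)<\rho,\qquad\abs{\pr_V(y'-y)}\leq\frac{3\delta}{2^j-1}\leq2\rho\,\theta.
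\end{equation}

\smallskip
\noindent\textbf{Step 3.--} \emph{Projection.} Rescale $B(o,2\rho)$ to the unit ball. Let $\lambda$ be the image of $\mu|_{B(o,2\rho)}$, multiplied by $(2\rho)^{-\alpha}$. By \eqref{eq:frostman}, for $r\in[\theta,1]$,
\[
\lambda(B(z,r))\leq C\delta^{-3\eta}r^\alpha\leq\theta^{-\e}r^\alpha.
\]
Since $W(o)\leq\delta^{-\eta}$, Corollary~\ref{cor:nonconc}(2) shows that $V(\gamma,o)$ satisfies the second hypothesis of Lemma~\ref{lem:proj}. If $y$ is heavy, then by \eqref{eq:tube} the tube through its rescaled image has $\lambda$-mass greater than
\[
(2\rho)^{-\alpha}\delta^{\alpha+\e'}=2^{-4\alpha}\theta^{\alpha/2}\delta^{\e'}>\theta^{\alpha/2+\e}.
\]
By Lemma~\ref{lem:proj}, the expected $\mu$-mass of these points $y$ is at most $\theta^\e\mu(B(o,2\rho))$. Summing over $o$ and over the $O(\ell)$ values of $j$, we get at most $C\ell\,\delta^{2\e'}$. This proves \eqref{eq:heavy}.
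\end{proof}

\section{Proof of the main results}\label{sec:end}

\subsection{Spectral gap}
Let $P_\nu\psi=\sum_\gamma\nu(\gamma)\,\psi\circ\gamma$ be the Markov operator on $Y$. Call a function on $Y$ \textbf{centered} if its integral over each connected component of $Y$ vanishes. The operator $P_\nu$ preserves centered functions.

\begin{pro}\label{pro:gap}
If $\psi$ is Lipschitz and centered, then $\norm{P_\nu^n\psi}_{L^2(Y)}\leq Ce^{-cn}\norm{\psi}_{\Lip}$.
\end{pro}

\begin{proof}
We first recall the argument of DeWitt and Dolgopyat \cite{DD} for the essential spectrum. Let $\Delta\geq0$ be the Laplacian of $Y$, and let $U_\gamma f=f\circ\gamma^{-1}$, a unitary operator on $L^2(Y)$. The operator
\[
Q=\E\big[U_{\gamma_N}^{-1}(1+\Delta)^{-s/2}U_{\gamma_N}\big]
\]
is pseudodifferential of order $-s$, with principal symbol $\E\abs{\xi\circ D\gamma_N^{-1}}^{-s}$ at the covector $\xi$. By \eqref{eq:UE} and the identification of covectors with vectors, this symbol is at most $\frac14\abs{\xi}^{-s}$ for $N$ large. By convexity, $\norm{\E\,U_{\gamma_N}f}^2_{H^{-s/2}}\leq\langle Qf,f\rangle$. So $\E\,U_{\gamma_N}$ has essential norm at most $1/2$ on $H^{-s/2}$. By duality, $P_\nu$ has essential spectral radius less than $1$ on $H^{s/2}$.

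It remains to show that a centered $f\in H^{s/2}$ satisfying $P_\nu f=\omega f$, with $\abs{\omega}\geq1$, is zero. Suppose that it is not. Since $P_\nu$ is an average of unitary operators, $\abs{\omega}=1$ and $f\circ\gamma=\omega f$ for all $\gamma$ in the support of $\nu$. So $\abs{f}$ is invariant, hence bounded by Theorem~\ref{thm:known}(1). Then each power $f^k$ belongs to $H^{s/2}$, with eigenvalue $\omega^k$. There are only finitely many eigenvalues of modulus $1$, so $\omega$ is a root of unity.

Thus $f$ is invariant under a finite index subgroup $\Gamma'$, which we may take to preserve each component of $Y$. The pair $(X,\Gamma')$ is admissible. By Theorem~\ref{thm:known}(1), $\Gamma'$ is ergodic on each component of $Y$. So $f$ is locally constant, hence zero.
\end{proof}

\begin{pro}\label{pro:equi}
Under the hypotheses of Proposition~\ref{pro:dim}, there are $C,c>0$ such that $\abs{\int\psi\,d\mu_n}\leq Ce^{-cn}\norm{\psi}_{\Lip}$ for all $\mu_0\in\cM$, all $n$, and all centered Lipschitz functions $\psi$.
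\end{pro}

\begin{proof}
Take $c$ from Proposition~\ref{pro:gap}, and put $\eta=c/4L$. By Proposition~\ref{pro:dim}, $\cM$ has dimension at least $2d-\eta$, with constants $A$ and $\tau$. For $n$ large, set $\delta=e^{-n/(A+1)}$ and $\ell=\lfloor\log(1/\delta)/2L\rfloor$. Then $n-\ell\geq A\log(1/\delta)$. Let $\mu'\leq\mu_{n-\ell}$ be given by the definition of dimension.

Spread each point mass of $\mu'$ uniformly over the ball of radius $\delta$ around it. We get a measure with density at most $C\delta^{-\eta}$. The integral of $P_\nu^\ell\psi$ changes by at most $C\delta e^{L\ell}\norm{\psi}_{\Lip}$. By Proposition~\ref{pro:gap},
\[
\Big|\int\psi\,d\mu_n\Big|=\Big|\int P_\nu^\ell\psi\,d\mu_{n-\ell}\Big|\leq C\big(\delta^\tau+\delta e^{L\ell}+\delta^{-\eta}e^{-c\ell}\big)\norm{\psi}_{\Lip}.
\]
The last two terms in the parentheses are $O(\delta^{1/2})$ and $O(\delta^\eta)$.
\end{proof}

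If $\psi$ is any Lipschitz function on $Y$, subtracting its mean on each component makes it centered. So Proposition~\ref{pro:equi} gives estimates of the form (a) and (b).

\subsection{Proof of Theorem~\ref{thm:A}}
Fix a finite generating set $S$ of $\Gamma$, and let $\Delta_S$ be the set of probability measures with support $S$. Let $t_0$ be admissible and $\nu_0\in\Delta_S$. Proposition~\ref{pro:total} gives a neighborhood $T_0$ of $t_0$. Apply Theorem~\ref{thm:sparse} to $\nu_0$ and $K=p^{-1}(T_0)$. We get a number $\e>0$ and a set
\[
\cE(t_0,\nu_0)=\bigcap_A\limsup_n\,p(B_n(A))
\]
of Hausdorff dimension $0$.

Let $t\in T_0\setminus\cE(t_0,\nu_0)$. For some $A$, the fiber $X_t$ is disjoint from $B_n(A)$ for all large $n$. If $\nu\in\Delta_S$ satisfies $\nu(\gamma)<e^{\e/2}\nu_0(\gamma)$ for all $\gamma\in S$, then for the $\nu$-walk and all large $n$,
\begin{equation}\label{eq:unifsep}
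\sup_{x,y\in X_t}\Prob\big(\dist(\gamma_nx,y)\leq e^{-An}\big)\leq e^{-\e n/2}.
\end{equation}
The conditions $t\in\mathrm{int}(T_0)$ and $\nu<e^{\e/2}\nu_0$ define an open neighborhood of $(t_0,\nu_0)$ in $T\times\Delta_S$. Countably many such neighborhoods cover all pairs $(t,\nu)$ with $t$ admissible, and there are countably many sets $S$. We let $\cE$ be the union of the corresponding sets $\cE(t_0,\nu_0)$. It has Hausdorff dimension $0$.

Now let $t\notin\cE$ be admissible, and let $\nu$ be arbitrary, so that \eqref{eq:unifsep} holds. Given a small $\delta$, put $k=\lfloor\log(1/\delta)/A\rfloor$. By the Markov property, for $n\geq k$ and any starting point, the law of $\gamma_nx$ gives mass at most $e^{-\e k/2}$ to every ball of radius $\delta$. Hence every set of probability measures on $X$ or on $\Sigma$ has positive dimension.

Assertion (b) follows from Proposition~\ref{pro:equi}, applied to the Dirac masses on $\Sigma$. For (a), let $n(x)=\lceil c^{-1}\log W(x)\rceil$, with $c$ as in Corollary~\ref{cor:nonconc}(3). Let $\cM$ be the set of laws of $\gamma_{n(x)}x$, for $x\in X\setminus\Sigma$. The integral of $W$ is bounded on $\cM$. By Proposition~\ref{pro:equi}, the left-hand side of (a) is at most
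\[
\min\big(2,\ Cd_\Sigma(x)^{-a}e^{-c'n}\big)\,\norm{\psi}_{\Lip}
\]
for some $a\geq1$ and $c'>0$. This gives (a), with rate $c'/a$. The last assertion of the theorem is Proposition~\ref{pro:noreal}.\qed

\subsection{Proof of Theorem~\ref{thm:C}}
Apply Theorem~\ref{thm:sparse} with $M=K=X$. A point which is not separated belongs to $\limsup_nB_n(A)$ for every large $A$. This proves the last assertion.

Let $x$ satisfy \eqref{eq:sep}, and let $\mu_n$ be the law of $\gamma_nx$. Let $B$ be a ball of radius $\delta$, and let $k\leq n$ be large. By the Cauchy--Schwarz inequality and \eqref{eq:M2},
\begin{align*}
\mu_n(B)^2&\leq\iint\Prob\big(\dist(\gamma_{n-k}y,\gamma_{n-k}y')\leq2\delta\big)\,d\mu_k(y)\,d\mu_k(y')\\
&\leq e^{-k/A}+C\delta^s\big(1+e^{-c(n-k)+sAk}\big).
\end{align*}
Here the first term accounts for the pairs with $\dist(y,y')\leq e^{-Ak}$. Take $k=\lfloor cn/(c+sA)\rfloor$. For $n\geq\log(1/\delta)$, the right-hand side is at most a fixed positive power of $\delta$. So $\cM=\{\delta_x\}$ has positive dimension. Proposition~\ref{pro:equi} applies, with $Y=\Sigma$ if $x\in\Sigma$ and $Y=X$ otherwise.

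Conversely, assume that (a) or (b) holds at $x$. Testing it on a bump function shows that every ball of radius $r$ has $\mu_n$-mass at most $C(r^2+e^{-cn}/r)$. With $r=e^{-cn/2}$, this gives \eqref{eq:sep}.\qed

\subsection{Proof of Corollary~\ref{cor:B}}
Let $\mathcal W\subset\P^{26}$ be the Zariski open set of Wehler surfaces whose three projections onto $(\P^1)^2$ are finite. The group $\Gamma$ acts holomorphically on the universal family over $\mathcal W$. It is non-elementary, and the product of two distinct involutions is parabolic. By \cite[Thm.~A]{CD2}, $(X,\Gamma)$ is admissible outside a countable union of proper subvarieties. This union has measure $0$ in $\P^{26}(\C)$, and meets $\P^{26}(\R)$ in a set of measure $0$.

Let $G=\mathsf{PGL}_2(\C)^3$. By the normal bundle sequence, the kernel of the Kodaira--Spencer map at $X\in\mathcal W$ is isomorphic to $H^0(X,T(\P^1)^3|_X)$. This space is the Lie algebra of $G$, because the three projections $X\to\P^1$ have connected fibers. So the kernel is the tangent space to the $G$-orbit, which has complex dimension $9$.

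Thus $\mathcal W$ is locally the product of a $17$-dimensional transversal $T$, over which the family is effective, and of an open subset of $G$, along which the dynamics does not change. In such a product, the parameters lying over $\cE$ form a set of Hausdorff dimension at most $18$. This set has measure $0$ both in $\P^{26}(\C)$ and in $\P^{26}(\R)$. Hence (a) and (b) hold for almost every complex surface and for almost every real one.

By the last assertion of Theorem~\ref{thm:A} and Fubini's theorem, $\Sigma$ is empty for almost every complex surface. For a real admissible surface, $X(\R)$ is a proper closed invariant surface, or is empty, so it is a union of components of $\Sigma$.\qed

\end{document}
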